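\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\F{\mathcal{F}}
\def\PP{\mathbf{P}}
\def\EE{\mathbf{E}}
\def\QQ{\mathbf{Q}}
\def\ep{\epsilon}
\def\ka{\kappa}
\def\la{\lambda}
\def\ga{\gamma}
\def\de{\delta}
\def\si{\sigma}
\def\Om{\Omega}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Non-existence of Fisher-KPP transition fronts]{Non-existence of transition fronts in Fisher-KPP equations in weakly space-time heterogeneous media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Fisher-KPP equations, with nonlocal dispersal or with diffusion, whose growth rate depends on both time and space. Transition fronts are known to exist if the growth rate depends only on time, or only on space and with small oscillation. We show that an arbitrarily weak space-time noise destroys all of them. Almost surely, and in every dimension, the only entire solutions of bounded width are $0$ and $1$, and every solution with nonzero localized or front-like initial data has unbounded width. We then show that the same holds for generic space-time almost periodic media and for generic perturbations that vanish at infinity.
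\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is concerned with transition fronts of the equation
\begin{equation}\label{main-eqn}
u_t=\D u+a(t,x)g(u),\quad (t,x)\in\R\times\R^d,
\end{equation}
where $d\ge1$ and the dispersal operator satisfies
\begin{itemize}
\item[\bf(H1)] {\it Either $\D u=\Delta u$ (the local case), or $\D u=J\ast u-u$ (the nonlocal case), where $J\ge0$ is even, bounded and continuous, $\int J=1$, and $\int J(x)e^{\la|x|}dx<\infty$ for all $\la>0$.}
\end{itemize}
The nonlinearity is of Fisher-KPP type in the following sense.
\begin{itemize}
\item[\bf(H2)] {\it $g\in C^1([0,1])$, $g(0)=g(1)=0$, $g>0$ on $(0,1)$, $g'(0)=1$, and $g(u)/u$ is nonincreasing.}
\end{itemize}
The growth rate $a$ is a bounded continuous function with $\inf a>0$. We call such a function a \textit{medium}. Solutions always take values in $[0,1]$.

When $d=1$, a \textit{transition front} in the sense of Berestycki and Hamel \cite{BH12} (see also \cite{Sh04}) is an entire solution $0<u<1$ for which there is $X:\R\to\R$ with
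\begin{equation*}
\lim_{x\to-\infty}u(t,x+X(t))=1,\quad\lim_{x\to\infty}u(t,x+X(t))=0\quad\text{uniformly in }t\in\R.
\end{equation*}
The essential requirement is that the interface has bounded width. To express this in any dimension, in the manner of \cite{Zl17}, let $\bar u(t,x)$ be the integral of $u(t,\cdot)$ over $x+[0,1)^d$. For $0<\theta<\theta'<1$, set
\begin{equation*}
E_\theta(t)=\{x:\bar u(t,x)\ge\theta\},\qquad L_{\theta,\theta'}(t)=\sup_{x\in E_\theta(t)}\dist(x,E_{\theta'}(t)),
\end{equation*}
with $\dist(x,\emptyset)=\infty$ and $\sup\emptyset=0$. The averaging discards thin spikes, which nonlocal dispersal does not smooth out. Every $L_{\theta,\theta'}$ is bounded for a transition front. This is also true of transition fronts in $\R^d$ as defined in \cite{Ha16}.

Transition fronts have been constructed for many classes of Fisher-KPP equations on the line. In the nonlocal case, Shen and Shen \cite{ShSh} obtained them for arbitrary time dependence, and the range of speeds was enlarged in \cite{DJ22}. Periodic media were treated in \cite{CDM13,RSZ15}, and time independent media of small oscillation in \cite{LZ16}. In the local case, fronts exist when $a=a(t)$ \cite{Sh11,NR12}, when $a$ is periodic in $x$ and arbitrary in $t$ \cite{NR15}, and for classes of almost periodic $a=a(x)$ \cite{NR17}. Zlato\v s \cite{Zl12} proved, under a mild extra condition on $g$, that they exist for every $a=a(x)$ with $\sup a<2\inf a$.

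The known obstructions concern time independent media with strong heterogeneity. A sufficiently favorable patch excludes all fronts \cite{NRRZ12}. Unbounded width occurs in slowly varying media \cite{HN22} and in random media \cite{CDS23} with $\sup a>2\inf a$, and can occur when $\sup a=2\inf a$ \cite{DHH26}. Fast fronts are excluded in almost periodic media with a positive Lyapunov exponent \cite{LXZZ26}.

These results leave open the general problem of which \cite{ShSh} is a special case: do fronts exist when $a$ depends on both $t$ and $x$ without periodicity? The stability theory for such media in \cite{Sh17} takes existence as a hypothesis. Since arbitrary time dependence is harmless, and so is weak space dependence, one might expect a positive answer at least for weak heterogeneity. We show that the answer is negative, and that non-existence is typical.

We call a medium \textit{frontless} if the following hold for all $0<\theta<\theta'<1$.
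\begin{itemize}
\item[\rm(i)] Every entire solution other than $0$ and $1$ satisfies $\sup_{t\in\R}L_{\theta,\theta'}(t)=\infty$.
\item[\rm(ii)] Every solution whose initial datum is nonzero and tends to $0$ as $x\cdot e\to\infty$, for some unit vector $e$, satisfies $\limsup_{t\to\infty}L_{\theta,\theta'}(t)=\infty$.
\end{itemize}
Here functions that agree almost everywhere are identified. A frontless medium has no transition front, of any speed or shape.

Our first result concerns random media of the form
\begin{equation}\label{random-medium}
a(t,x)=a_0(t,x)+\sum_{(k,j)\in\Z\times\Z^d}\xi_{k,j}\,\chi(t-k,x-j).
\end{equation}
Write $\osc a=\sup_{t,x,y}|a(t,x)-a(t,y)|$. We assume
\begin{itemize}
\item[\bf(H3)] {\it $a_0$ is a medium that is Lipschitz and almost periodic in $x$, uniformly in $t$. The latter means that for each $\ep>0$ the set of $h\in\R^d$ with $\sup_{t,x}|a_0(t,x+h)-a_0(t,x)|\le\ep$ is relatively dense.}
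\item[\bf(H4)] {\it The $\xi_{k,j}$ are i.i.d., nonnegative, bounded and not almost surely constant. The function $\chi\ge0$ is Lipschitz and supported in $[-1,1]^{1+d}$, and its integer translates sum to $1$. In the nonlocal case with $d\ge2$, we also require $\osc a_0+\|\xi\|_\infty<1$.}
\end{itemize}
For instance, $a_0$ may be a constant or any medium depending only on $t$.

\begin{thm}\label{thm-random}
Assume (H1)--(H4). Then the medium \eqref{random-medium} is almost surely frontless.
\end{thm}

The noise may be as small as we like, in any $C^\nu$ norm if $\chi$ is smooth. Thus the theorems of \cite{ShSh,NR12,NR15} do not survive perturbation, and the criterion $\sup a<2\inf a$ has no space-time analogue with any constant larger than $1$ in place of $2$. We stress that the exceptional null set does not depend on the solution. This is essential, because a transition front might be tailored to the whole realization, including its future.

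Our second result shows that randomness is not needed.

\begin{thm}\label{thm-generic}
Assume (H1) and (H2), and let $\nu\ge0$ be an integer. Let $\mathcal X$ be one of the following sets of media, with the uniform $C^\nu$ distance:
\begin{itemize}
\item[\rm(a)] the media whose derivatives up to order $\nu$ are Bohr almost periodic on $\R^{1+d}$;
\item[\rm(b)] the media $a_0+b$, where $a_0$ is fixed and satisfies (H3), and the derivatives of $b$ up to order $\nu$ are continuous and tend to $0$ as $|t|+|x|\to\infty$.
\end{itemize}
In the nonlocal case with $d\ge2$, restrict $\mathcal X$ to media with $\osc a<1$, and assume $\osc a_0<1$ in {\rm(b)}. Then the frontless media contain a dense $G_\delta$ subset of $\mathcal X$.
\end{thm}

In particular, there are arbitrarily small $b$, vanishing at infinity, for which the equation $u_t=u_{xx}+(1+b(t,x))u(1-u)$ has no transition front.

The proofs have two ingredients. The first is a \textit{trap}. If the medium is slightly unfavorable near the interface and slightly favorable further ahead, the decay rate of the leading edge drops by a definite amount. A finite cascade of such patterns, at different scales, makes the leading edge too flat for a front. Any one solution falls into traps at a positive rate. A related effect was found by Khanin, Khmelev and Sobolevskii \cite{KKS}, who showed that a bounded time dependent potential can accelerate action minimizers to unbounded velocities.

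The second ingredient is a deterministic \textit{coding theorem}. Near their interfaces, over a time span $T$, all solutions can be approximated by $e^{o(T^d)}$ solutions that do not depend on the future of the medium. This allows a union bound over all solutions. The proof uses the Doob transform of the Feynman-Kac formula and a martingale form of the general relative entropy inequality of \cite{MMP05}.

The paper is arranged as follows. Section \ref{sec-prelim} collects basic estimates. Traps are constructed in Section \ref{sec-trap}, and the coding theorem is proved in Section \ref{sec-code}. Section \ref{sec-proof} contains the proofs of Theorems \ref{thm-random} and \ref{thm-generic} and some remarks on their scope.

\section{Preliminary estimates}\label{sec-prelim}

In this section we assume (H1) and (H2), and all media take values in a fixed interval $[a_-,a_+]\subset(0,\infty)$. Constants $c,C>0$ may change from line to line, but never depend on the solution.

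\subsection{Comparison estimates}

Let $W$ be the L\'evy process with generator $\D$, and let $p_t$ be the law of $W_t$. It is symmetric, and $\EE e^{\la\cdot W_t}=e^{tH(\la)}$ with $H\ge0$ continuous on $\R^d$. By Doob's inequality,
\begin{equation}\label{tail}
\PP\Big(\sup_{s\le t}|W_s|\ge\rho\Big)\le2d\,e^{C_0t-\rho}.
\end{equation}
We have $p_t=\pi_t\,dx$ in the local case and $p_t=e^{-t}\de_0+\pi_t\,dx$ in the nonlocal case. For $t>0$ the function $\pi_t$ is bounded, continuous and positive. In the nonlocal case, positivity holds because $J\ast J>0$ near $0$.

Solutions are Borel functions satisfying the variation of constants formula. The Cauchy problem is well posed and obeys the comparison principle. For a bounded Borel function $q$, let $S^q(t,s)$ be the solution operator of $v_t=\D v+qv$. The Feynman-Kac formula and its dual read
\begin{align}
S^q(t,s)w(x)&=\EE\Big[e^{\int_0^{t-s}q(t-r,x+W_r)dr}w(x+W_{t-s})\Big],\label{FK}\\
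\int\phi\,S^q(t,s)w\,dx&=\int w(x)\,\EE\Big[e^{\int_0^{t-s}q(s+r,x+W_r)dr}\phi(x+W_{t-s})\Big]dx.\label{FK-dual}
\end{align}
The \textit{potential} of a solution $u$ is $q=ag(u)/u\in[0,a]$, with $q=a$ where $u=0$. Then $u(t)=S^q(t,s)u(s)$.

For $j\in\Z^d$, let $I_j=j+[0,1)^d$, and write $[x]=j$ if $x\in I_j$. Put $m_j(w)=\int_{I_j}w$, and $m_j(t)=m_j(u(t))$ when the solution is clear. The closed ball with center $x$ and radius $R$ is $B(x,R)$.

\begin{lem}\label{lem-basic}
Let $u$ be a solution in the medium $a$, with potential $q$.
\begin{itemize}
\item[\rm(i)] For each $R$ there is $c_R\in(0,1]$ with $u(t+1,x)\ge c_R\int_{B(x,R)}u(t)$. After increasing $C_0$, we have $u(t+n,x)\ge e^{-C_0n}m_j(t)$ for integers $n\ge1$ and $|[x]-j|_\infty\le n$.
\item[\rm(ii)] Any other solution $\tilde u$ in the same medium satisfies $|\tilde u-u|(t)\le S^q(t,s)|\tilde u-u|(s)$.
\item[\rm(iii)] Any solution $\tilde u$ in a medium $\tilde a$ satisfies
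\begin{equation*}
|\tilde u-u|(t)\le e^{a_+(t-s)}\Big(p_{t-s}\ast|\tilde u-u|(s)+\int_s^tp_{t-r}\ast|\tilde a-a|(r)\,dr\Big).
\end{equation*}
\item[\rm(iv)] For $\theta\in(0,1)$ and $R>0$ there is $C$ such that $u(t',x)\ge\theta$ whenever $|x-j|\le R$ and $t'\ge t+C(1+|\ln m_j(t)|)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Since $q\ge0$, we have $u(t+1)\ge\pi_1\ast u(t)$. The second claim follows by iteration.

(ii) The difference solves the linear equation with potential $a(g(\tilde u)-g(u))/(\tilde u-u)$. This is bounded, and is at most $q$ because $g(u)/u$ is nonincreasing. Now use \eqref{FK}. The proof of (iii) is the same, with the additional source $(\tilde a-a)g(\tilde u)$.

(iv) Let $\beta=a_-g(\theta)/\theta$. The principal Dirichlet eigenvalue of $\D$ on a ball tends to $0$ as the radius grows, by the Rayleigh quotient. Let $\varphi\ge0$ be a principal eigenfunction on a large ball, extended by zero, so that $\D\varphi\ge-\frac\beta2\varphi$. Translate and normalize it so that $\max\varphi=\varphi(0)=1$. For small $c$ and $r\ge t+1$, the function
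\begin{equation*}
\min\{\theta,\,c\,m_j(t)e^{\beta(r-t-1)/2}\}\,\varphi(\cdot-x)
\end{equation*}
is a sub-solution. By (i), it lies below $u$ at $r=t+1$. Evaluating at $x$ gives the claim.
\end{proof}

\subsection{Sharp profiles}

Let $N\ge2$ be an integer. For $w:\R^d\to[0,1]$, put $\Om(w)=\{j\in\Z^d:m_j(w)\ge1/N\}$. We say that $w$ is \textit{$N$-sharp on} a set $B$ if
\begin{equation*}
m_j(w)\le Ne^{-\dist(j,\Om(w))/N}\quad\text{for all }j\in B\cap\Z^d.
\end{equation*}
We omit $B$ when $B=\R^d$, and we write $\Om_n=\Om(u(n))$.

\begin{lem}\label{lem-width}
Suppose that $L_{\theta,\theta'}$ is bounded on $[t_0,\infty)$ or on $\R$. Then there is $N$ such that $u(n)$ is $N$-sharp for all integers $n$ in that interval.
\end{lem}

\begin{proof}
We have $\bar u(t+s)\le e^{a_+s}p_s\ast\bar u(t)$. Choose $s_0,L'>0$ so that $e^{a_+s}(\theta+\PP(|W_s|>L'))<\theta'$ for $s\le s_0$. For such $s$, the set $E_{\theta'}(t+s)$ lies within distance $L'$ of $E_\theta(t)$, and hence within a bounded distance of $E_{\theta'}(t)$. By iteration, $E_{\theta'}(t+s)$ lies within distance $C(1+s)$ of $E_{\theta'}(t)$ for all $s\ge0$. Lemma \ref{lem-basic}(iv) now gives
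\begin{equation*}
\dist(j,E_{\theta'}(n))\le C(1+|\ln m_j(n)|).
\end{equation*}
Each point of $E_{\theta'}(n)$ is within $\sqrt d$ of some $i$ with $m_i(n)\ge2^{-d}\theta'$. The claim follows for large $N$.
\end{proof}

\begin{lem}\label{lem-speed}
For each $N$ there are positive integers $V$ and $C_1$ such that the following hold.
\begin{itemize}
\item[\rm(i)] Let $\tau\ge1$ be an integer. If $u(n)$ is $N$-sharp on $B(j,V\tau)$ and $\dist(j,\Om_n)\ge V\tau$, then $j\notin\Om_{n+\tau}$.
\item[\rm(ii)] If $j\in\Om_n$, then $i\in\Om_{n+C_1|i-j|_\infty}$ for every $i\in\Z^d$.
\end{itemize}
\end{lem}

\begin{proof}
In (i), the bound $u(n+\tau)\le e^{a_+\tau}p_\tau\ast u(n)$ gives
\begin{equation*}
m_j(n+\tau)\le e^{a_+\tau}\Big(2^dNe^{-V\tau/(2N)}+\PP\big(|W_\tau|\ge V\tau/2-\sqrt d\big)\Big).
\end{equation*}
By \eqref{tail}, this is less than $1/N$ if $V$ is large. Part (ii) follows by iterating Lemma \ref{lem-basic}(iv) with $\theta=1/2$.
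\end{proof}

Given a half-line or the whole line of times, define the \textit{arrival time} $\Theta(j)$ as the first integer $n$ in it with $j\in\Om_n$. If $\Theta$ is finite somewhere, Lemma \ref{lem-speed} gives
\begin{equation}\label{arrival}
|\Theta(i)-\Theta(j)|\le C_1|i-j|,\qquad\frac{\Theta(j)-n}{C_1}\le\dist(j,\Om_n)\le V(\Theta(j)-n).
\end{equation}
The second pair of inequalities holds whenever $n<\Theta(j)$ and $u(n)$ is $N$-sharp.

\section{Construction of traps}\label{sec-trap}

In this section and the next we assume (H1)--(H4). A \textit{realization} is a medium \eqref{random-medium} with arbitrary values $\xi_{k,j}\in[0,\|\xi\|_\infty]$. We take $a_\pm$ to bound all realizations. Let $\F_n=\si(\xi_{k,j}:k\le n)$. The medium up to time $n$ is $\F_n$-measurable.

\begin{prop}\label{prop-trap}
For each $N$ there are positive integers $\ell_0,R_0$ and $p_0\in(0,1)$ with the following property. Let $z\in\Z^d$ and $\rho\ge R_0$, and let $u$ be a solution on $[n,\infty)$ with $u(n)$ measurable with respect to $\F_n$. On the event $R_0\le\dist(z,\Om_n)\le\rho$, we have
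\begin{equation*}
\mathbb P\big(u(n),\dots,u(n+\ell_0)\text{ are all $N$-sharp on }B(z,\rho+R_0)\,\big|\,\F_n\big)\le1-p_0.
\end{equation*}
This remains true if some of the variables $\xi_{k,j}$ with $|j-z|>\rho+R_0$ are replaced by $0$.
\end{prop}

\subsection{Flattening the leading edge}

Choose $0\le\beta_-<\beta_+$ and $p>0$ with $\mathbb P(\xi\le\beta_-)\ge p$ and $\mathbb P(\xi\ge\beta_+)\ge p$. Put $\si=\beta_+-\beta_-$ and $a_1=a_0+\beta_-$.

Fix a unit vector $e$. We say that $u(n)$ is \textit{$(\ka,D,R)$-flat at} $y\in\Z^d$ if
\begin{equation*}
m_y(n)\ge e^{-\ka D}\quad\text{and}\quad\Om_n\cap\{x\in B(y,R):\zeta(x)>0\}=\emptyset,
\end{equation*}
where $\zeta(x)=(x-y)\cdot e+D$. Thus the leading edge decays at average rate at most $\ka$ over a distance $D$. The next lemma lowers this rate.

\begin{lem}\label{lem-flatten}
Given $N$ and $\ka_0\ge1$, there are $K\ge1$, $D_0$ and $\ga\in(0,\frac12]$, independent of $e$, with the following property. Let
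\begin{equation*}
\tfrac1{2N}\le\ka\le\ka_0,\quad D\ge D_0,\quad R\ge8D,\quad\tau=\lfloor D/K\rfloor.
\end{equation*}
Suppose that $u(n)$ is $(\ka,D,R)$-flat at $y$ and $N$-sharp on $B(y,R)$. Suppose also that, for $n<k\le n+\tau$ and $|j-y|\le R$,
\begin{equation}\label{pattern}
\xi_{k,j}\le\beta_-\ \text{ if }\zeta(j)\le D/2,\qquad\xi_{k,j}\ge\beta_+\ \text{ if }\zeta(j)>D/2.
\end{equation}
Then $u(n)$ or $u(n+\tau)$ is $(\ka-\ga,D',R/4)$-flat at some $y'\in B(y,R/2)$, for some $D'\in[\ga D,2D]$.
\end{lem}

\begin{proof}
Define
\begin{equation*}
F(x)=\EE\exp\Big(\int_0^{\tau-1}a_1(n+1+s,x+W_s)\,ds+\ka e\cdot W_{\tau-1}\Big),\qquad F^*=\sup F.
\end{equation*}
Then $1\le F^*\le e^{C\tau}$. Define $X>0$ by $e^{\ka X}=F^*e^{\si\tau/4}$, and let $\mathcal B$ be the event $\sup_{s\le\tau}|W_s|\le D/16$. By \eqref{tail} and the Cauchy-Schwarz inequality, we can fix $K$ so large that
\begin{equation}\label{choice-K}
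\begin{gathered}
X\le D/4,\qquad V\tau\le D/4,\qquad(a_++1)\tau\le D/(2N),\\
e^{a_+\tau}\,\EE\big[1+e^{\ka e\cdot W_{\tau-1}};\mathcal B^c\big]\le e^{-(\si+1)\tau}.
\end{gathered}
\end{equation}
Set $\ga=\min\{\frac12,\si/(16K\ka_0)\}$. We take $D_0$ large below; in particular $\tau\ge D/(2K)$.

Suppose first that some $j\in B(y,R/2)$ with $\zeta(j)\le D/2$ satisfies $m_j(n)\ge e^{\si\tau/8-\ka\zeta(j)}$. Since $m_j\le1$, we have $\zeta(j)\ge\si\tau/(8\ka_0)\ge\ga D$. Also $\si\tau/8\ge\ga\zeta(j)$. So the conclusion holds at time $n$, with $y'=j$ and $D'=\zeta(j)$. We may therefore assume
\begin{equation}\label{upper-n}
m_j(n)\le e^{\si\tau/8-\ka\zeta(j)}\quad\text{for }j\in B(y,R/2)\text{ with }\zeta(j)\le D/2.
\end{equation}

\medskip\noindent\textbf{Step 1.} We show that no $j\in\Om_{n+\tau}\cap B(y,3R/8)$ has $\zeta(j)>X$. If $\zeta(j)>D/4$, this follows from Lemma \ref{lem-speed}(i). Let $X<\zeta(j)\le D/4$, and apply \eqref{FK} at a point of $I_j$. Paths in $\mathcal B$ stay in $B(j,D/8)$, where $a\le a_1$ during $[n+1,n+\tau]$ by \eqref{pattern}. The other paths contribute at most $e^{-\tau}$. Hence
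\begin{equation*}
u(n+\tau)\le e^{-\tau}+S^{a_1}(n+\tau,n+1)S^{a_+}(n+1,n)\big[u(n)1_{B(j,D/8)}\big]\quad\text{on }I_j.
\end{equation*}
Using \eqref{FK-dual} with $\phi=e^{\ka\zeta}$, and then \eqref{upper-n}, we find
\begin{equation*}
m_j(n+\tau)\le e^{-\tau}+Ce^{-\ka X}F^*\int_{B(j,D/8)}e^{\ka\zeta}u(n)\le e^{-\tau}+CD^de^{-\si\tau/8}<\frac1N.
\end{equation*}

\medskip\noindent\textbf{Step 2.} We find a large mass near $y$. If $|a_1(\cdot,\cdot+h)-a_1|\le\si/8$, then $F(x+h)\ge e^{-\si\tau/8}F(x)$. By (H3), there is therefore a ball $B^*$ of fixed radius, within a fixed distance of $y$, on which $F\ge\frac12e^{-\si\tau/8}F^*$. Lemma \ref{lem-basic}(i) gives $u(n+1)\ge\ep1_{B^*}$, where $\ep=ce^{-\ka D}$ and $c\le1$.

Let $v\le u$ be the solution with $v(n+1)=\ep1_{B^*}$. Up to time $n+\tau$ we have $v\le\ep e^{a_+\tau}\le e^{-\tau}$, so its potential is at least $a-\si/8$. Paths in $\mathcal B$ starting in $B^*$ stay in $B(y,D/10)$, where $a\ge a_1+\si$ during $[n+1,n+\tau]$. By \eqref{FK-dual} and \eqref{choice-K},
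\begin{equation*}
\int_{B(y,D/10)}e^{\ka\zeta}u(n+\tau)\ge\ep e^{7\si(\tau-1)/8}\int_{B^*}e^{\ka\zeta}\big(F-e^{-(\si+1)\tau}\big)\ge cF^*e^{3\si\tau/4}.
\end{equation*}
So there is $y'\in B(y,D/8)$ such that, with $D'=\zeta(y')-X\in[D/2,2D]$,
\begin{equation*}
m_{y'}(n+\tau)\ge cD^{-d}e^{\si\tau/2-\ka D'}\ge e^{\si\tau/4-\ka D'}\ge e^{-(\ka-\ga)D'}.
\end{equation*}
Together with Step 1, this is the conclusion at time $n+\tau$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-trap}}

We first obtain a flat profile, and then iterate Lemma \ref{lem-flatten}. Let $\tau_1$ be a large integer and $D_1=V\tau_1$. Let $j_0\in\Om_n$ be nearest to $z$, put $e=(z-j_0)/|z-j_0|$, and choose $y\in\Z^d$ within $\sqrt d$ of $j_0+3D_1e$. All choices are made by a fixed measurable rule. Applying Lemma \ref{lem-basic}(i) $\tau_1$ times gives
\begin{equation*}
m_y(n+\tau_1)\ge e^{-\ka_0D_1},
\end{equation*}
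with $\ka_0\ge1$ independent of $\tau_1$. Take $K,D_0,\ga$ from Lemma \ref{lem-flatten} for this $\ka_0$, with $D_0>2N\ln N$. Put $\iota=\lceil\ka_0/\ga\rceil$, fix $\tau_1$ so that $\ga^\iota D_1\ge D_0$, and set
\begin{equation*}
R_1=8^{\iota+1}D_1,\qquad R_0=4R_1^2,\qquad\ell_0=\tau_1+\iota2^\iota D_1.
\end{equation*}

Since $|z-j_0|\ge R_0$, the set $\{x\in B(j_0,2R_1):(x-j_0)\cdot e\ge1\}$ is closer to $z$ than $j_0$ is. Hence it misses $\Om_n$. If $u(n)$ is $N$-sharp on $B(j_0,2R_1)$, Lemma \ref{lem-speed}(i) shows that $u(n+\tau_1)$ is $(\ka_0,D_1,R_1)$-flat at $y$.

Now proceed in stages. Suppose that the current profile is $(\ka,D,R)$-flat at $y$. If it is not $N$-sharp on $B(y,R)$, stop. Otherwise $\ka>1/(2N)$, because
\begin{equation*}
e^{-\ka D}\le m_y\le Ne^{-D/N}\quad\text{and}\quad D>2N\ln N.
\end{equation*}
If the current profile already satisfies the conclusion of Lemma \ref{lem-flatten}, pass to the new parameters. If it does not, request the pattern \eqref{pattern}. When the pattern occurs, advance time by $\tau$ and pass to the new parameters.

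After $i\le\iota$ stages we have $\ka=\ka_0-i\ga$, $\ga^iD_1\le D\le2^iD_1$ and $R=4^{-i}R_1\ge8D$. The balls $B(y,R)$ are nested and lie in $B(z,\rho+R_0)$. So, if all requested patterns occur, sharpness fails after at most $\iota$ stages, and no later than time $n+\ell_0$.

Each request is determined by the past and concerns at most $\ell_0(2R_1+1)^d$ future variables. It is therefore met with conditional probability at least $p^{\ell_0(2R_1+1)^d}$. We may take $p_0$ to be the $\iota$-th power of this number. \qed

\section{Coding of solutions}\label{sec-code}

Proposition \ref{prop-trap} applies to one solution at a time, and only to solutions that do not depend on the future. In this section we approximate all solutions by a small number of such solutions. The distribution of the $\xi_{k,j}$ plays no role.

\begin{prop}\label{prop-code}
Let $R\ge1$ and $\eta>0$. For every large integer $T$ there is a deterministic set $\mathcal C$ with $|\mathcal C|\le e^{\eta T^d}$, and there are solutions $u^{\mathsf c}$, $\mathsf c\in\mathcal C$, on $[2T,\infty)$, with the following properties.
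\begin{itemize}
\item[\rm(i)] $u^{\mathsf c}(n)$ is $\F_n$-measurable for every integer $n\ge2T$.
\item[\rm(ii)] In any realization, let $u$ be any solution on $[0,\infty)$. Let $(t_i,x_i)_{i\in\mathcal I}$ be a finite nonempty family with $t_i\in[2T,4T]\cap\Z$, $|x_i|\le T$ and $\int_{B(x_i,R)}u(t_i)\ge1/R$. Then some $\mathsf c\in\mathcal C$ satisfies
\begin{equation*}
\frac1{|\mathcal I|}\sum_{i\in\mathcal I}\int_{B(x_i,R)}|u^{\mathsf c}-u|(t_i)\,dx\le\eta.
\end{equation*}
\end{itemize}
\end{prop}

\subsection{The backward chain}

Fix $u$ and the points $(t_i,x_i)$, and note that $u>0$ for $t>0$. Let $q$ be the potential of $u$, and let $G_n(x,dy)$ be the kernel of $S^q(n,n-1)$. By \eqref{FK}, it lies between the law of $x+W_1$ and $e^{a_+}$ times that law.

Choose $i\in\mathcal I$ uniformly. Choose $Y_{t_i}\in B(x_i,R)$ with density proportional to $u(t_i)$, and run a Markov chain backward to time $0$ with transitions
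\begin{equation*}
\QQ(Y_{n-1}\in dy\mid Y_n=x)=\frac{u(n-1,y)}{u(n,x)}\,G_n(x,dy).
\end{equation*}
We write $\EE_\QQ$ for its expectation, and $\Delta_n=|Y_n-Y_{n-1}|$.

The factors $u$ telescope. Put $A=4a_++1$. For large $T$ and given $i$, the law of $(Y_{t_i},\dots,Y_n)$ has density at most $e^{AT}u(n,Y_n)\le e^{AT}$ with respect to the $p_1$-random walk started uniformly in $B(x_i,R)$. With $A'=A+4C_0+3$, this and \eqref{tail} give
\begin{equation}\label{range}
\QQ\big(u(n,Y_n)<e^{-(A+1)T}\big)+\QQ(|Y_n|>A'T)\le(2d+1)e^{-T},\quad n\le2T.
\end{equation}
By Jensen's inequality, the same density bound gives
\begin{equation}\label{steps}
\EE_\QQ\sum_{n=1}^{t_i}\Delta_n1_{\{\Delta_n>D\}}\le\varepsilon(D)T,\qquad
\varepsilon(D)=\inf_{\la>0}\frac{A+4\ln\EE e^{\la|W_1|1_{\{|W_1|>D\}}}}{\la}.
\end{equation}
Since $W_1$ has all exponential moments, $\varepsilon(0)<\infty$ and $\varepsilon(D)\to0$ as $D\to\infty$.

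Call $(n,x)$ \textit{$M$-regular} if $u(n,x)\le Mm_{[x]}(n-1)$. The next lemma replaces a backward Harnack inequality, which is not available here. It is proved in Subsection \ref{subsec-regular}.

\begin{lem}\label{lem-regular}
For every $\ep>0$ there is $M$ such that, for all large $T$,
\begin{equation*}
\sum_{n=1}^{2T}\QQ\big((n,Y_n)\text{ is not $M$-regular}\big)\le\ep T.
\end{equation*}
Neither $M$ nor the lower bound on $T$ depends on the realization, on $u$, or on the points $(t_i,x_i)$.
\end{lem}

\subsection{Proof of Proposition \ref{prop-code}}

Let $\ep\in(0,\frac12)$ be small. We first approximate $u$ within a large constant factor, along most of the chain. The ratio to $u$ then becomes nearly constant on large cubes, and can be corrected cheaply.

\medskip\noindent\textbf{Step 1.} We construct the coarse approximation. Let $b$ be a large integer. Let $\mathcal K\supset B(0,A'T)$ be a cube of side at most $3A'T$ made of cubes $K_1,K_2,\dots$ of the grid $b\Z^d$. Number them so that consecutive cubes share a face. Fix an integer $A''\ge A+2$, and set
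\begin{equation*}
\Gamma_j(n)=\max\{\ln m_j(n),-A''T\}\in[-A''T,0].
\end{equation*}
By Lemma \ref{lem-basic}(i), $\Gamma_{j'}(n+1)\ge\Gamma_j(n)-C_0$ if $|j-j'|\le1$. For neighbors $j,j'$ we get
\begin{equation*}
|\Gamma_j(n)-\Gamma_{j'}(n)|\le\Gamma_j(n+1)-\Gamma_j(n-1)+2C_0.
\end{equation*}
Let $\mathrm{Var}(n)$ be the sum of the left side over all neighboring pairs in $\mathcal K$. The right side telescopes in $n$, so $\sum_{n=1}^T\mathrm{Var}(n)\le CT^{d+1}$, with $C$ independent of $b$. Apply Lemma \ref{lem-regular} with $\ep/4$. We obtain $M$ and a time $n_0\in[2,T+1]$ such that
\begin{equation*}
\mathrm{Var}(n_0-1)\le4CT^d,\qquad\QQ\big((n_0,Y_{n_0})\text{ is not $M$-regular}\big)\le\ep.
\end{equation*}

Put $k_l=\lfloor\max_{j\in K_l}\Gamma_j(n_0-1)\rfloor\in[-A''T,0]$. Then $\sum_l|k_{l+1}-k_l|\le C'T^d$, with $C'$ independent of $b$. Since $\sum_{k\in\Z}e^{-|k|/b}\le3b$, the number of integer sequences with these two properties is at most
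\begin{equation*}
(A''T+1)\,e^{C'T^d/b}\,(3b)^{(3A'T/b)^d}.
\end{equation*}
Fix $b$ so that this is at most $e^{\eta T^d/3}$ for large $T$.

Let $\tilde u$ be the solution on $[n_0,\infty)$ whose initial value is $c_{b\sqrt d}\,e^{k_l}$ on each $K_l$ with $k_l>-A''T$, and $0$ elsewhere. By Lemma \ref{lem-basic}(i) and comparison, $\tilde u\le u$. Set
\begin{equation*}
h=\tilde u/u\in[0,1],\qquad h_n=h(n,Y_n),\qquad\de=c_{b\sqrt d}/(6M).
\end{equation*}
Suppose that $x\in\mathcal K$, that $(n_0,x)$ is $M$-regular, and that $u(n_0,x)\ge e^{-(A+1)T}$. For large $T$, the cube containing $x$ then has $k_l>-A''T$, and $h(n_0,x)\ge2\de$. By \eqref{range}, $\QQ(h_{n_0}<2\de)\le2\ep$.

Lemma \ref{lem-basic}(ii) gives
\begin{equation}\label{supermart}
h_n\ge\EE_\QQ[h_{n'}\mid Y_n],\quad n_0\le n'\le n\le2T.
\end{equation}
So $h_n<\de$ implies $\QQ(h_{n_0}<2\de\mid Y_n)>\frac12$. Consequently,
\begin{equation}\label{h-lower}
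\QQ(h_n<\de)\le4\ep,\quad n_0\le n\le2T.
\end{equation}

\medskip\noindent\textbf{Step 2.} We show that $h$ is locally almost constant at some time. Let $\Lambda$ be the set of numbers $(1+\ep)^k\le2/\de$ with $k=0,1,\dots$. Cover $B(0,A'T)$ by cubes of the grid $b'\Z^d$. Choose the integer $b'$, independent of $T$, so large that there are at most $e^{\eta T^d/3}$ ways to assign an element of $\Lambda$ to each cube.

By \eqref{supermart} and $h\le1$,
\begin{equation*}
\EE_\QQ(h_n-h_{n-1})^2\le\EE_\QQ(1-h_{n-1})^2-\EE_\QQ(1-h_n)^2.
\end{equation*}
The sum of the left sides over $n_0<n\le2T$ is thus at most $1$. Apply Lemma \ref{lem-regular} with $\ep\de/4$. We obtain $M'$ and a time $n_1\in[T+2,2T]$ such that
\begin{equation*}
\EE_\QQ(h_{n_1}-h_{n_1-1})^2\le4/T,\qquad\QQ\big((n_1,Y_{n_1})\text{ is not $M'$-regular}\big)\le\ep\de.
\end{equation*}
For $x$ in a cube $K$ of the grid $b'\Z^d$, put
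\begin{equation*}
\bar h(x)=\int_K\tilde u(n_1-1)\Big/\int_Ku(n_1-1).
\end{equation*}
We have $G_{n_1}(x,dy)\ge c1_K(y)\,dy$, with $c$ depending on $b'$. If $(n_1,x)$ is $M'$-regular, Jensen's inequality yields
\begin{equation*}
\EE_\QQ\big[(h_{n_1}-h_{n_1-1})^2\mid Y_{n_1}=x\big]\ge\frac{c\int_Ku(n_1-1)}{u(n_1,x)}\big(h(n_1,x)-\bar h(x)\big)^2\ge\frac c{M'}\big(h(n_1,x)-\bar h(x)\big)^2.
\end{equation*}
Hence, for large $T$,
\begin{equation}\label{h-const}
\EE_\QQ|h_{n_1}-\bar h(Y_{n_1})|\le\ep\de+\Big(\frac{4M'}{cT}\Big)^{1/2}\le2\ep\de.
\end{equation}

\medskip\noindent\textbf{Step 3.} We correct the approximation. On each cube of the cover, choose $\la\in\Lambda$ with $1\le\la\max\{\bar h,\de\}\le1+\ep$. There,
\begin{equation*}
|\la h-1|\le\frac2\de|h-\bar h|+\ep+2\cdot1_{\{h<\de\}}.
\end{equation*}
Let $\hat u$ be the solution on $[n_1,\infty)$ whose initial value is $\min\{1,\la\tilde u(n_1)\}$ on the cover, and $0$ elsewhere. By \eqref{range}, \eqref{h-lower} and \eqref{h-const},
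\begin{equation*}
\EE_\QQ\Big|\frac{\hat u}u(n_1,Y_{n_1})-1\Big|\le14\ep.
\end{equation*}
By Lemma \ref{lem-basic}(ii), the same bound holds with $t_i$ in place of $n_1$. That is,
\begin{equation*}
\frac1{|\mathcal I|}\sum_{i\in\mathcal I}\frac{\int_{B(x_i,R)}|\hat u-u|(t_i)}{\int_{B(x_i,R)}u(t_i)}\le14\ep.
\end{equation*}
Taking $14\ep|B(0,R)|\le\eta$ gives the estimate in (ii).

Finally, $\hat u$ is obtained by solving \eqref{main-eqn} forward in time from the data $\mathsf c=(n_0,n_1,(k_l),\la)$. Let $\mathcal C$ be the set of all data allowed above, and let $u^{\mathsf c}$ be the corresponding $\hat u$. Then (i) holds, and $|\mathcal C|\le T^2e^{2\eta T^d/3}\le e^{\eta T^d}$. \qed

\subsection{Proof of Lemma \ref{lem-regular}}\label{subsec-regular}

Let $2\le k\le n$ and $D>0$. By \eqref{FK} and Lemma \ref{lem-basic}(i),
\begin{equation*}
\QQ\big(0<|Y_{n-k}-x|\le D\mid Y_n=x\big)\le\frac{e^{a_+k}\|\pi_k\|_\infty}{u(n,x)}\int_{B(x,D)}u(n-k)\le C_{k,D}\frac{m_{[x]}(n-1)}{u(n,x)}.
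\end{equation*}
So the probability that $(n,Y_n)$ is not $M$-regular is at most
\begin{equation*}
C_{k,D}/M+\QQ(|Y_{n-k}-Y_n|>D)+\QQ(Y_{n-k}=Y_n).
\end{equation*}
By \eqref{steps}, the middle terms sum over $n$ to at most $k\varepsilon(0)T/D$. Choosing $k$, then $D$, then $M$, we see that it suffices to find $k$ such that
\begin{equation}\label{rests}
\sum_{n=k}^{2T}\QQ(Y_{n-k}=Y_n)\le\ep T/2\quad\text{for large }T.
\end{equation}
In the local case the left side vanishes. We treat the nonlocal case in three steps.

\medskip\noindent\textbf{Step 1.} Let $\omega(x)$ be the supremum of $|a(t,x_0+x)-a(t,x_0)|$ over all $t$, $x_0$ and all realizations. We claim that there are $\ga_0>0$ and a compactly supported $\varphi$, with $0\le\varphi\le1$ and $\int\varphi>0$, such that
\begin{equation}\label{gap}
J\ast\varphi\ge(\omega+\ga_0)\varphi.
\end{equation}
This is in the spirit of the criteria for principal eigenfunctions in \cite{Co10,SZ10}.

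If $d\ge2$, then $\sup\omega<1$, and we use the eigenfunction in the proof of Lemma \ref{lem-basic}(iv). If $d=1$, then $\omega(x)\le L|x|$ for some $L>0$. Choose $x_*>2r>0$ with $J\ge c>0$ on $[x_*-2r,x_*+2r]$, and let
\begin{equation*}
\varphi=\frac{1_{[-r,r]}+B1_{[x_*-r,x_*+r]}}{\ga_0+L|x|},\qquad0<\ga_0\le1.
\end{equation*}
For $B$ large, independently of $\ga_0$, we have $J\ast\varphi\ge1$ on $[-r,r]$. On $[x_*-r,x_*+r]$ we have $J\ast\varphi\ge\frac{2c}L\ln(1+Lr/\ga_0)$, which is at least $B$ for small $\ga_0$. Normalizing $\varphi$ proves the claim.

\medskip\noindent\textbf{Step 2.} We show that the mass which does not jump is exponentially small. More precisely, there is $\ga>0$ such that
\begin{equation}\label{resting-mass}
\mu_j(s,t):=\int_{I_j}e^{\int_s^t(q(r,x)-1)dr}u(s,x)\,dx\le Ce^{-\ga(t-s)}m_j(t),\quad0\le s\le t.
\end{equation}
Choose $c_0\in(0,1)$ with $a_+(1-g(c_0)/c_0)\le\ga_0/2$. For $x_0\in I_j$, let
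\begin{equation*}
\alpha(r)=c\,m_j(s)\exp\int_s^r\big(a(r',x_0)-1+\ga_0/2\big)dr'.
\end{equation*}
For small $c$ we have $\alpha(s+1)\le c_0$ and $\alpha(s+1)\varphi(\cdot-x_0)\le u(s+1)$. By \eqref{gap}, $\alpha(r)\varphi(\cdot-x_0)$ is a sub-solution for $r\ge s+1$, as long as $\alpha\le c_0$. During that period, Lemma \ref{lem-basic}(i) gives $m_j(r+1)\ge c'\alpha(r)$.

Let $s'$ be the first time in $[s,t]$ at which $m_j\ge c'c_0$, and let $s'=t$ if there is none. If $s'\ge s+2$, then $\alpha\le c_0$ on $[s+1,s'-1]$, so $m_j(s')\ge c'\alpha(s'-1)$. If $s'<s+2$, then $m_j(s')\ge e^{-2}m_j(s)$. Since $x_0$ is arbitrary and $q\le a$, in both cases
\begin{equation*}
\mu_j(s,s')\le Ce^{-\ga_0(s'-s)/2}m_j(s').
\end{equation*}
This proves \eqref{resting-mass} if $s'=t$.

Let $s'<t$. By Lemma \ref{lem-basic}(iv), we have $u\ge\frac12$ and $J\ast u\ge\frac14$ on $I_j$ at all times after $s'+C$. There, $\partial_t\ln u\ge q-1+\frac14$. Hence $e^{\int_{s'}^t(q-1)}\le Ce^{-(t-s')/4}$ on $I_j$, and also $m_j(t)\ge c$. Again \eqref{resting-mass} follows.

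\medskip\noindent\textbf{Step 3.} Call a maximal interval $[t-l,t]$ on which $Y$ is constant a \textit{rest} of length $l$. Almost surely, $Y_{n-k}=Y_n$ implies that $Y$ is constant on $[n-k,n]$. So the sum in \eqref{rests} is at most the expected total length of the rests with $l\ge k$. Note that $G_n(x,\{x\})=\exp\int_{n-1}^n(q(r,x)-1)dr$. Fix a small $\beta\in(0,1)$. There are three kinds of rests.

The first kind has $t=t_i$. By \eqref{resting-mass}, $Y$ is constant on $[t_i-l,t_i]$ with probability at most $Ce^{-\ga l}$. This rest has bounded expected length.

The second kind has $t<t_i$ and $\Delta_{t+1}>\beta l$. By \eqref{steps}, the expected total length of these rests is at most $\beta^{-1}\varepsilon(\beta k)T$.

The third kind has $t<t_i$ and $0<\Delta_{t+1}\le\beta l$. Let $l'=\lceil\beta l\rceil\le l$. Given $Y_{t+1}=x$, the probability of such a rest on $[t-l,t]$ is at most
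\begin{equation*}
\frac{e^{a_+}\|\pi_1\|_\infty}{u(t+1,x)}\sum_{|j-[x]|_\infty\le l'}\mu_j(t-l,t).
\end{equation*}
By \eqref{resting-mass} and Lemma \ref{lem-basic}(i),
\begin{equation*}
\mu_j(t-l,t)\le e^{a_+l'}\mu_j(t-l,t-l')\le Ce^{(a_++\ga+C_0)l'-\ga l}u(t+1,x).
\end{equation*}
For small $\beta$, the probability is therefore at most $Ce^{-\ga l/2}$. These rests have expected total length at most $CT\sum_{l\ge k}le^{-\ga l/2}$.

Taking $k$ large proves \eqref{rests}. \qed

\section{Non-existence of transition fronts}\label{sec-proof}

We now combine Propositions \ref{prop-trap} and \ref{prop-code}. Let $T$ be a positive integer and $(n,z)\in\Z\times\Z^d$. We say that a medium admits an \textit{$(N,T)$-passage at $(n,z)$} if it has a solution $u$ on $[n,\infty)$ such that $u(n),\dots,u(n+4T)$ are $N$-sharp, and the arrival time at $z$ lies in $[n+3T,n+7T/2]$.

\subsection{Passages are unlikely}

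\begin{lem}\label{lem-passage}
Assume (H1) and (H2). If a medium is not frontless, then there is $N$ such that, for all large $T$, it admits an $(N,T)$-passage at some $(n,z)$ with $n\in\{-5T,T\}$ and $|z|\le T^2$.
\end{lem}

\begin{proof}
Suppose that an entire solution $u$, other than $0$ and $1$, has bounded width. By Lemma \ref{lem-width}, it is $N$-sharp at all integer times. By Lemma \ref{lem-basic}(iv), $\Theta(0)<\infty$, and $\Theta(0)=-\infty$ would force $u\equiv1$. So $\Theta(0)$ is finite. By \eqref{arrival}, for large $T$ some $j$ with $|j|\le CT$ has $\Theta(j)\le-2T$. Along a shortest lattice path from $j$ to $0$, the arrival time changes by at most $C_1$ per step. So the path contains $z$ with $\Theta(z)\in[-2T,-2T+C_1]$. This gives a passage at $(-5T,z)$.

Suppose instead that property (ii) of frontless media fails for $u$. Then $u$ is $N$-sharp at all integer times $n\ge n_*$, for some $n_*$. The set $\Om_{n_*}$ is nonempty. By \eqref{FK}, it lies in a half-space $\{x\cdot e\le C\}$. Count arrival times from $n_*$. By \eqref{arrival}, some $j$ with $|j|\le CT$ has $\Theta(j)\ge5T$. A shortest lattice path from a fixed point of $\Om_{n_*}$ to $j$ contains $z$ with $\Theta(z)\in[4T,4T+C_1]$. This gives a passage at $(T,z)$.
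\end{proof}

\begin{prop}\label{prop-key}
Assume (H1)--(H4), and let $[a_-,a_+]\subset(0,\infty)$ contain the values of all realizations. For each $N$ there is $\de>0$ such that the following holds for all large $T$, uniformly in $(n,z)$. Outside an event of probability at most $e^{-\de T^d}$, no medium $a'$ with values in $[a_-,a_+]$ and
\begin{equation*}
|a'-a|\le e^{-T^2}\quad\text{on }[n,n+4T]\times B(z,T^2)
\end{equation*}
admits an $(N,T)$-passage at $(n,z)$.
\end{prop}

\begin{proof}
All earlier constants are unchanged when $a_0$ is translated, so we take $(n,z)=(0,0)$ and reuse these letters.

\medskip\noindent\textbf{Step 1.} We choose the parameters. Take $V,C_1$ from Lemma \ref{lem-speed} for $N$. Take $\ell_0,R_0,p_0$ from Proposition \ref{prop-trap} for $2N$. For a multiple $\ell$ of $\ell_0$, put $\ep_\ell=e^{-7V\ell/N}/(2N)$. By \eqref{tail}, there is an integer $K\ge12V$, independent of $\ell$, such that $R=K\ell$ satisfies
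\begin{equation}\label{choice-R}
e^{a_+\ell}(1+a_+\ell)\,\PP\Big(\sup_{s\le\ell}|W_s|\ge R-11V\ell-\sqrt d\Big)\le\ep_\ell/3
\end{equation}
for large $\ell$. Fix $\ell\ge R_0+2N+\sqrt d$ so large that, in addition,
\begin{equation}\label{choice-l}
2Ne^{-(\ell/C_1-R_0)/N}<\frac1{2N},\qquad2(6C_1K+3)(1-p_0)^{\ell/(2\ell_0)}\le e^{-3}.
\end{equation}
Let $Z=\{z\in3R\Z^d:|z|\le T/(2C_1)\}$. Then $|Z|\ge\de T^d$ for some $\de>0$ and all large $T$. Apply Proposition \ref{prop-code} with this $R$ and with $\eta=\min\{\de,e^{-a_+\ell}\ep_\ell/6\}$.

\medskip\noindent\textbf{Step 2.} We define the exceptional event. For $z\in Z$, let $a^z$ be the medium \eqref{random-medium} with $\xi_{k,j}$ replaced by $0$ whenever $|j-z|>R+\sqrt d$. Then $a^z=a$ on $\R\times B(z,R)$, and different $z$ involve disjoint sets of variables.

Let $\mathsf c\in\mathcal C$ and $t\in\ell\Z\cap[2T,4T]$. Let $w$ be the solution in the medium $a^z$ with $w(t)=u^{\mathsf c}(t)$, and put $\Om'_n=\{j:m_j(w(n))\ge1/(2N)\}$. Let $\mathcal G(\mathsf c,z,t)$ be the event that, for all integers $n\in[t,t+\ell]$,
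\begin{equation}\label{local}
R_0\le\dist(z,\Om'_n)\le3V\ell\quad\text{and}\quad w(n)\text{ is $2N$-sharp on }B(z,4V\ell).
\end{equation}
Applying Proposition \ref{prop-trap} $\ell/\ell_0$ times gives
\begin{equation*}
\mathbb P(\mathcal G(\mathsf c,z,t)\mid\F_t)\le(1-p_0)^{\ell/\ell_0}.
\end{equation*}
These events are $\F_{t+\ell}$-measurable. For fixed $\mathsf c$ and $t$ and distinct $z$, they are conditionally independent given $\F_t$.

Call a family $(t_z)_{z\in Z}$ in $\ell\Z\cap[2T,4T]$ \textit{admissible} if $|t_z-t_{z'}|\le(3C_1K+1)\ell$ for neighbors $z,z'$ in $Z$. There are at most $(4T+1)(6C_1K+3)^{|Z|}$ such families. Let $\mathcal E$ be the union of the events $\bigcap_{z\in Z'}\mathcal G(\mathsf c,z,t_z)$ over all $\mathsf c\in\mathcal C$, all admissible families, and all $Z'\subset Z$ with $|Z'|\ge|Z|/2$. By successive conditioning, each of these events has probability at most $(1-p_0)^{\ell|Z|/(2\ell_0)}$. By \eqref{choice-l},
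\begin{equation*}
\mathbb P(\mathcal E)\le e^{\eta T^d}(4T+1)e^{-3|Z|}\le e^{-\de T^d}.
\end{equation*}

\medskip\noindent\textbf{Step 3.} We show that a passage implies $\mathcal E$. Let $u'$ realize a passage in a medium $a'$ as in the statement, and let $\Om_n$ and $\Theta$ refer to $u'$. By \eqref{arrival}, $\Theta(z)\in[5T/2,4T]$ for $z\in Z$, and the family
\begin{equation*}
t_z=\ell\big(\lfloor\Theta(z)/\ell\rfloor-2\big)
\end{equation*}
is admissible. Moreover,
\begin{equation}\label{distance}
\ell/C_1\le\dist(z,\Om_n)\le3V\ell\quad\text{for }t_z\le n\le t_z+\ell.
\end{equation}

Let $u$ be the solution in the medium $a$ with $u(0)=u'(0)$. By Lemma \ref{lem-basic}(iii) and \eqref{tail}, $|u-u'|\le\ep_\ell/3$ on $[0,4T]\times B(0,2T)$ for large $T$. In particular, $\int_{B(z,R)}u(t_z)\ge1/(2N)\ge1/R$. Proposition \ref{prop-code} therefore provides $\mathsf c$ such that
\begin{equation*}
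\int_{B(z,R)}|u^{\mathsf c}-u|(t_z)\le2\eta
\end{equation*}
for at least half of the $z\in Z$.

Fix such a $z$, and let $w$ be as in Step 2 with $t=t_z$. Lemma \ref{lem-basic}(iii) and \eqref{choice-R} give
\begin{equation*}
|m_j(w(n))-m_j(u'(n))|\le\ep_\ell\quad\text{for }|j-z|\le11V\ell,\quad t_z\le n\le t_z+\ell.
\end{equation*}
Hence $\Om_n\cap B(z,11V\ell)\subset\Om'_n$. For $|j-z|\le4V\ell$, it follows from \eqref{distance} that $\dist(j,\Om'_n)\le\dist(j,\Om_n)\le7V\ell$, and so
\begin{equation*}
m_j(w(n))\le Ne^{-\dist(j,\Om_n)/N}+\ep_\ell\le2Ne^{-\dist(j,\Om_n)/N}.
\end{equation*}
Thus $w(n)$ is $2N$-sharp on $B(z,4V\ell)$, and $\dist(z,\Om'_n)\le3V\ell$. By \eqref{distance} and \eqref{choice-l}, the last display also shows that $\Om'_n$ misses $B(z,R_0)$. This is \eqref{local}. Therefore $\mathcal G(\mathsf c,z,t_z)$ occurs for at least half of the $z\in Z$, and $\mathcal E$ occurs.
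\end{proof}

\subsection{Proof of Theorem \ref{thm-random}}

Fix $N$, and apply Proposition \ref{prop-key} with $a'=a$. The series $\sum_T(2T^2+1)^de^{-\de T^d}$ converges. By the Borel-Cantelli lemma, almost surely, for all large $T$ there is no $(N,T)$-passage at any $(n,z)$ with $n\in\{-5T,T\}$ and $|z|\le T^2$. This holds simultaneously for all $N$. By Lemma \ref{lem-passage}, the medium is almost surely frontless. \qed

\subsection{Proof of Theorem \ref{thm-generic}}

The set $\mathcal X$ is open in a complete metric space, so it is a Baire space. Let $\mathcal X_{N,T_0}$ consist of the media in $\mathcal X$ that, for every $T\ge T_0$, admit an $(N,T)$-passage at some $(n,z)$ with $n\in\{-5T,T\}$ and $|z|\le T^2$. By Lemma \ref{lem-passage}, it suffices to show that each $\mathcal X_{N,T_0}$ is nowhere dense.

In case (a), let $a^*\in\mathcal X$ be a trigonometric polynomial, and put $a_0=a^*$. In case (b), let $a^*\in\mathcal X$ be such that $a^*-a_0$ has compact support. In each case such $a^*$ are dense, and $a_0$ satisfies (H3). Consider \eqref{random-medium} with $\chi$ smooth and with $\xi_{k,j}$ uniform on $\{0,\ep\}$. For small $\ep$, (H4) holds. Choose $a_\pm$ so that $a^*$, $a_0$ and all nearby media take values in $[a_-,a_+]$.

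For large $T\ge T_0$, some realization $a$ avoids the exceptional events of Proposition \ref{prop-key} for all $n\in\{-5T,T\}$ and $|z|\le T^2$. Keep its variables with $|k|,|j|_\infty\le3T^2$. Extend them periodically in case (a), and by zero in case (b). Let $b_T$ be the resulting sum in \eqref{random-medium}.

Then $\|b_T\|_{C^\nu}\le C\ep$, and $a^*+b_T\in\mathcal X$. For large $T$, this medium coincides with $a$ on all the cylinders $[n,n+4T]\times B(z,T^2)$ under consideration. By Proposition \ref{prop-key}, a neighborhood of $a^*+b_T$ misses $\mathcal X_{N,T_0}$. Since $\ep$ is arbitrary, $\mathcal X_{N,T_0}$ is nowhere dense. \qed

\subsection{Some remarks}

We close with three comments on the scope of the results.

\smallskip\noindent(i) Some assumption on the background $a_0$ is necessary, because a moving habitat can hold a front in place. Let $d=1$ and $\D=\partial_{xx}$, and suppose that $a\le1$ for $x\ge3t$ and $a\ge3$ for $x\le3t-1$. Then $\min\{1,e^{3t-x}\}$ is a super-solution. For small $\ep$, let $\phi(y)=\ep e^{-3y/2}\cos(y/2)$ for $|y|\le\pi$, and $\phi=0$ elsewhere. Then $\sup_{y_0\ge1+\pi}\phi(x-3t+y_0)$ is a smaller sub-solution. An entire solution lies between the two, and it is a transition front by Lemma \ref{lem-basic}(iv). The assumptions on $a$ hold on an open set of media.

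\smallskip\noindent(ii) The theorems concern uniformly bounded width. They give no rate at which the width grows along a sequence of times. They do not exclude weaker objects, such as random waves whose widths are tight but unbounded.

\smallskip\noindent(iii) The monotonicity of $g(u)/u$, which is not assumed in \cite{ShSh}, is essential to Lemma \ref{lem-basic}(ii). The oscillation condition for nonlocal dispersal in dimension $d\ge2$ is used only for \eqref{gap}. We do not know whether either can be removed.

\end{document}
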